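\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\boldsymbol G}
\newcommand{\Lcl}{L^{\mathrm{cl}}}
\newcommand{\avg}{\frac1{2\pi}\int_0^{2\pi}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Lieb-Thirring conjecture holds on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\ge2$, the Lieb-Thirring inequality averaged over one period of the harmonic oscillator is shown to hold with the classical constant exactly when $\gamma\ge1$. This proves the conjectured kinetic energy bound for all states that commute with the oscillator. The sharp constant in the Strichartz inequality for orthonormal functions in $\R^2$ is also found.
\end{abstract}
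\maketitle

\section{Introduction}

We study the Schr\"odinger operator $-\Delta+V$ in $L^2(\R^d)$ and the Lieb-Thirring inequalities \cite{LT}
\begin{equation}\label{LT}
\tr(-\Delta+V)_-^\gamma\le L_{\gamma,d}\int_{\R^d}V_-^{\gamma+\frac d2}\,dx ,
\end{equation}
where $A_\pm=(|A|\pm A)/2$. By Weyl's law the best constant is at least
\begin{equation}\label{cl}
\Lcl_{\gamma,d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+\frac d2+1)} .
\end{equation}

The two constants agree for $\gamma\ge3/2$, by \cite{LT,AL} for $d=1$ and by Laptev and Weidl \cite{LW} for all $d$. For $d=1$ the remaining values were found in \cite{HLT} ($\gamma=1/2$) and, in 2026, by Read and Schulz \cite{RS} ($\gamma=1$) and in \cite{OAI} ($1/2<\gamma<3/2$). For $d\ge2$, Hundertmark, Laptev and Weidl \cite{HLW} proved $L_{1,d}\le2\Lcl_{1,d}$. The factor $2$ was lowered to $\pi/\sqrt3$ in \cite{DLL}, to $1.456$ in \cite{FHJN} and to $2/\sqrt3$ in \cite{RS}.

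Lieb and Thirring conjectured that $L_{1,d}=\Lcl_{1,d}$ for $d\ge3$. Equivalently, every orthonormal system $u_1,\dots,u_N$ should satisfy
\begin{equation}\label{conj}
\sum_j\int|\nabla u_j|^2dx\ge K_d\int\Big(\sum_j|u_j|^2\Big)^{1+\frac2d}dx,
\qquad K_d=\frac d{d+2}\,(\Lcl_{0,d})^{-\frac2d}.
\end{equation}
For $d=1,2$ this is false, and for $\gamma<1$ the classical constant fails in every dimension \cite{HR}; see also \cite{FLW}. For quadratic potentials the classical bound at $\gamma=1$ was verified by de la Bret\`eche \cite{Br} and Laptev \cite{La2}.

In this paper we show that \eqref{conj} is true on average. Let
\[
H_0=-\Delta+|x|^2,\qquad U_t=e^{-itH_0/2},\qquad u_t=U_tu .
\]
The group $U_t$ rotates phase space and preserves orthonormality. Our main result, Theorem~\ref{main}, gives for every $d\ge2$ and every orthonormal system
\begin{equation}\label{avgkin}
\int_0^{2\pi}\sum_j\int|\nabla u_{j,t}|^2dx\,dt\ \ge\ K_d\int_0^{2\pi}\!\!\int\Big(\sum_j|u_{j,t}|^2\Big)^{1+\frac2d}dx\,dt .
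\end{equation}
The constant is sharp, and nothing is assumed about symmetry or about the size of $N$. For $d=3$ it is $K_3=9.115\ldots$, whereas the bound of \cite{RS} applied at each time gives $8.28\ldots$.

Two consequences involve no time variable. First, \eqref{conj} itself holds whenever the span of the $u_j$ is invariant under $H_0$. Second, if $P_n$ are the eigenprojections of $H_0$, then for all $V$
\begin{equation}\label{blocks}
\sum_n\tr\big(P_n(-\Delta+V)P_n\big)_-^\gamma\le\Lcl_{\gamma,d}\int V_-^{\gamma+\frac d2}dx,\qquad\gamma\ge1,\quad d\ge2 .
\end{equation}
These results fall short of the conjecture. We do not remove the average, and we do not improve the bound $L_{1,d}\le(2/\sqrt3)\Lcl_{1,d}$.

The proof uses the lifting in the dimension from \cite{La1,LW,HLW}. There the whole loss comes from the first, one-dimensional step. We replace it by a two-dimensional step for operator-valued densities, which loses nothing (\S3), and lift it in \S4. The new ingredient is an identity which expresses the time average through partial traces. For a single function, time integrals were turned into rotation averages in a related way by Hundertmark and Zharnitsky \cite{HZ}.

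In \S5 we pass to the free evolution. There we also determine the best constant, for $d=2$, in the Strichartz inequality of Frank, Lewin, Lieb and Seiringer \cite{FLLS}. It is again the classical one.

\section{Notation and Auxiliary Material}

Let $\G$ be a separable Hilbert space and let $p=-i\nabla$. We write $\|\cdot\|_{\mathfrak S_r}$ for the Schatten norms. The operators $H_0$ and $U_t$ act in $L^2(\R^d,\G)$, and
\[
\Sigma=\{u\in H^1(\R^d,\G):\ |x|u\in L^2\}
\]
is the form domain of $H_0$. One has
\begin{equation}\label{rot}
U_t^*xU_t=x\cos t+p\sin t,\qquad U_t^*pU_t=p\cos t-x\sin t .
\end{equation}
Hence for $u\in\Sigma$ and $k=1,\dots,d$
\begin{equation}\label{virial}
\avg\|\partial_ku_t\|^2dt=\frac12\big(\|\partial_ku\|^2+\|x_ku\|^2\big).
\end{equation}

A \emph{state} is an operator $D=\sum_{j=1}^N\nu_j\langle\cdot,u_j\rangle u_j$, where the $u_j\in\Sigma$ are orthonormal and $0\le\nu_j\le1$. Its density at time $t$ is the nonnegative operator on $\G$ given by
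\[
\rho_t(x)=\sum_j\nu_j\langle\cdot,u_{j,t}(x)\rangle_{\G}\,u_{j,t}(x).
\]

Let $V(t,x)$ be a measurable family of nonpositive compact operators on $\G$ with
\begin{equation}\label{V}
\int_0^{2\pi}\!\!\int_{\R^d}\tr V_-^{\,r}\,dx\,dt<\infty\qquad\text{for some } r>\max(1,d/2).
\end{equation}
On $\Sigma$ we consider the form
\[
q[u]=\avg\!\!\int_{\R^d}\big(\|\nabla u_t\|^2_{\G}+\langle V(t,x)u_t,u_t\rangle_{\G}\big)\,dx\,dt .
\]
By \eqref{virial} its first part is the form of $H_0/2$. By the H\"older and Gagliardo-Nirenberg inequalities, the second part is bounded by $C\|H_0^{1/2}u\|^{d/r}\|u\|^{2-d/r}$. Since $d/r<2$, the form $q$ is closed and bounded below. We denote its operator by $Q_V$. If $V$ does not depend on $t$, then $Q_V=\bigoplus_nP_n(-\Delta+V)P_n$.

We use three known results.

\smallskip\noindent
(A) \cite{LW} If $n\ge1$, $\gamma\ge3/2$, and $V$ is a nonpositive operator-valued function on $\R^n$ with $\tr V_-^{\gamma+n/2}\in L^1$, then
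\[
\tr(-\Delta\otimes\boldsymbol1_{\G}+V)_-^\gamma\le\Lcl_{\gamma,n}\int_{\R^n}\tr V_-^{\gamma+\frac n2}dx .
\]

\smallskip\noindent
(B) \cite[Chapter 1]{Fol} For $\zeta=(\xi,\eta)\in\R^{2n}$ let $W(\zeta)=e^{i(\xi\cdot x+\eta\cdot p)}$ in $L^2(\R^n)$. For trace class $S$ and $f\in L^1\cap L^2(\R^{2n})$,
\begin{gather}
\label{moyal}\int|\tr W(\zeta)S|^2d\zeta=(2\pi)^n\|S\|_{\mathfrak S_2}^2,\\
\label{weyl}\Big\|\int f(\zeta)W(\zeta)\,d\zeta\Big\|^2_{\mathfrak S_2}=(2\pi)^n\|f\|_{L^2}^2 .
\end{gather}
Summing over matrix elements in a basis of $\G$ extends \eqref{moyal} to trace class operators on $L^2(\R^n)\otimes\G$. The trace then becomes the partial trace over $L^2(\R^n)$, and $|\cdot|$ becomes the Hilbert-Schmidt norm on $\G$.

\smallskip\noindent
(C) \cite{Dr} The X-ray transform in $\R^3$ is bounded from $L^2$ to $L^4$, and its norm is attained at $(1+|X|^2)^{-1}$, $X\in\R^3$. If lines are parametrized by slope and intercept, this reads
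\begin{equation}\label{xray}
\iint_{\R^2\times\R^2}\Big|\int_\R f(t,x+tv)\,dt\Big|^4dx\,dv\le2\pi^2\|f\|_{L^2(\R^3)}^4 .
\end{equation}
Indeed, the arclength factor $(1+|v|^2)^{2}$ cancels against the invariant measure $(1+|v|^2)^{-2}dx\,dv$ on lines. For $f=(1+t^2+|x|^2)^{-1}$ the left side equals $2\pi^6$, and $\|f\|_{L^2}^2=\pi^2$.

\section{A sharp bound in the case $d=2$ and $\gamma=1$}

\subsection{An inequality for operator-valued densities}
This section is devoted to the following statement.

\begin{theorem}\label{two}
For every state $D$ on $L^2(\R^2,\G)$,
\begin{equation}\label{twoeq}
2\pi\cdot\avg\!\!\int_{\R^2}\tr\rho_t(x)^2\,dx\,dt\le\frac12\tr H_0D .
\end{equation}
If $\G=\mathbb C$, equality holds if and only if $D$ is the spectral projection of $H_0$ for an interval $(-\infty,E]$.
\end{theorem}

\noindent\textbf{Remark.} Here $2\pi=K_2$. The equality for these projections was observed by Brack and van Zyl \cite{BZ}. Without the average, the inequality \eqref{conj} fails for $d=2$ already for one function.

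\subsection{Partial Trace Lemma}
Let $h=-d^2/ds^2+s^2$ in $L^2(\R)$. Its normalized eigenfunctions $\phi_n$, $n\ge0$, have eigenvalues $2n+1$. The next lemma is an operator-valued form of the bound for $h$ used in \cite{Br,La2}.

\begin{lemma}\label{partial}
Let $\boldsymbol K$ be a separable Hilbert space and let $0\le D\le1$ be a trace class operator on $L^2(\R)\otimes\boldsymbol K$. Let $S$ be its partial trace over $L^2(\R)$. Then
\[
\tr S^2\le\tr(h\otimes\boldsymbol1)D .
\]
Equality holds if and only if, for some orthonormal basis $\{e_j\}$ of $\boldsymbol K$ and some integers $m_j\ge0$, $D$ is the projection onto the span of the vectors $\phi_n\otimes e_j$ with $n<m_j$.
\end{lemma}

\begin{proof}
Let $\{e_j\}$ be an eigenbasis of $S$ with eigenvalues $m_j$. Define $g_j:[0,\infty)\to[0,1]$ by
\[
g_j(\tau)=\langle D(\phi_n\otimes e_j),\phi_n\otimes e_j\rangle,\qquad n\le\tau<n+1 .
\]
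Then $\int g_j=m_j$, and since $0\le g_j\le1$,
\[
\tr(h\otimes\boldsymbol1)D=\sum_j\int_0^\infty2\tau g_j(\tau)\,d\tau\ge\sum_j\int_0^{m_j}2\tau\,d\tau=\tr S^2 .
\]
Equality means that each $g_j$ is the characteristic function of $[0,m_j)$. Then the $m_j$ are integers and all diagonal entries of $D$ are $0$ or $1$. As $0\le D\le1$, the off-diagonal entries vanish. The converse follows from the same computation.
\end{proof}

\subsection{Averaging Lemma}
For $\omega\in\mathbb S^1$ let $\omega^\perp$ be its rotation by $\pi/2$. The coordinates $x\cdot\omega$ and $x\cdot\omega^\perp$ split $L^2(\R^2)$ into a tensor product. Let $D_\omega$ be the partial trace of $D$ over the variable $x\cdot\omega^\perp$. It acts in $L^2(\R)\otimes\G$.

\begin{lemma}\label{identity}
For every state $D$ on $L^2(\R^2,\G)$,
\[
\int_0^{2\pi}\!\!\int_{\R^2}\tr\rho_t(x)^2\,dx\,dt=\frac1{2\pi}\int_{\mathbb S^1}\tr D_\omega^2\,d\omega .
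\]
\end{lemma}

\begin{proof}
Let $\Phi(\xi,\eta)$ be the partial trace of $W(\xi,\eta)D$ over $L^2(\R^2)$. It is a trace class operator on $\G$ which depends continuously on $(\xi,\eta)$. By \eqref{rot},
\[
\int e^{i\xi\cdot x}\rho_t(x)\,dx=\Phi(\xi\cos t,\xi\sin t).
\]
We apply Plancherel's theorem and write $\xi=r\omega$:
\[
\int_0^{2\pi}\!\!\int\tr\rho_t^2\,dx\,dt=\frac1{(2\pi)^2}\int_{\mathbb S^1}\int_0^{2\pi}\!\!\int_0^\infty
\|\Phi(r\omega\cos t,r\omega\sin t)\|_{\mathfrak S_2}^2\,r\,dr\,dt\,d\omega .
\]
Now we regard $(r,t)$ as polar coordinates of a point $(a,b)\in\R^2$. The two inner integrals become
\begin{equation}\label{plane}
\iint_{\R^2}\|\Phi(a\omega,b\omega)\|_{\mathfrak S_2}^2\,da\,db .
\end{equation}
The operator $W(a\omega,b\omega)$ acts only in the variable $x\cdot\omega$, where it is the one-dimensional operator $W(a,b)$. Thus $\Phi(a\omega,b\omega)$ is the partial trace of $W(a,b)D_\omega$ over $L^2(\R)$. By \eqref{moyal} with $n=1$, the integral \eqref{plane} equals $2\pi\tr D_\omega^2$.
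\end{proof}

\subsection{Proof of Theorem~\ref{two}}
Put $h_\omega=(\omega\cdot p)^2+(\omega\cdot x)^2$. Lemma~\ref{partial} in the variable $x\cdot\omega^\perp$ gives
\begin{equation}\label{each}
\tr D_\omega^2\le\tr h_{\omega^\perp}D,\qquad\omega\in\mathbb S^1 .
\end{equation}
The mean of $h_{\omega^\perp}$ over $\mathbb S^1$ is $H_0/2$. Together with Lemma~\ref{identity} this proves \eqref{twoeq}.

Now let $\G=\mathbb C$. In any orthonormal coordinates, a spectral projection of $H_0$ for $(-\infty,E]$ projects onto the span of the $\phi_m\otimes\phi_n$ with $m+n$ below a fixed bound. So it gives equality in \eqref{each} for all $\omega$.

Conversely, equality in \eqref{twoeq} forces equality in \eqref{each} for almost every $\omega$. After a rotation we may assume that it holds for both coordinate directions and for a direction not parallel to either. By Lemma~\ref{partial}, $D$ is a projection which commutes with the three corresponding operators $h_\omega$.

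Commutation with the first two shows that the range of $D$ is spanned by some of the products $\phi_m\otimes\phi_n$. Commutation with the third shows that the range is invariant under $a_1^*a_2+a_2^*a_1$, where $a_1,a_2$ are the annihilation operators. This operator connects $(m,n)$ with $(m\pm1,n\mp1)$ by nonzero matrix elements. Hence the range is a sum of full eigenspaces of $H_0$. By Lemma~\ref{partial} it is also invariant under $a_1$, so these eigenspaces are the lowest ones.\qed

\section{The classical constant for $\gamma\ge1$, $d\ge2$}

\subsection{The main result}
We return to the operator $Q_V$ in $L^2(\R^d,\G)$.

\begin{theorem}\label{main}
Let $d\ge2$ and $\gamma\ge1$, and let $V$ satisfy \eqref{V} with $r=\gamma+d/2$. Then the negative spectrum of $Q_V$ is discrete and
\begin{equation}\label{maineq}
\tr(Q_V)_-^\gamma\le\Lcl_{\gamma,d}\,\avg\!\!\int_{\R^d}\tr V_-^{\gamma+\frac d2}\,dx\,dt .
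\end{equation}
The constant cannot be lowered. For $0\le\gamma<1$ the inequality is false.
\end{theorem}

\noindent\textbf{Remark.} For potentials independent of $t$ this is \eqref{blocks}. A positive part of the potential can be dropped by the variational principle.

\begin{proof}
Let first $\gamma=1$. By the min-max principle it suffices to prove, for every finite orthonormal system $\{u_j\}\subset\Sigma$, that
\begin{equation}\label{goal}
\sum_jq[u_j]\ge-\Lcl_{1,d}\,\avg\!\!\int_{\R^d}\tr V_-^{1+\frac d2}\,dx\,dt .
\end{equation}
Write $x=(y,z)\in\R^2\times\R^{d-2}$ and $\G'=L^2(\R^{d-2},\G)$. For $d=2$ we put $\G'=\G$ and $\Lcl_{2,0}=1$. Let
\[
\sigma_t(y)=\sum_j\langle\cdot,u_{j,t}(y,\cdot)\rangle_{\G'}\,u_{j,t}(y,\cdot).
\]
The group factorizes as $U_t=U_t^y\otimes U_t^z$. The second factor is a unitary operator on $\G'$ which does not depend on $y$, so it does not change $\tr\sigma_t(y)^2$. Theorem~\ref{two} with $\G'$ in place of $\G$, together with \eqref{virial}, therefore gives
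\begin{equation}\label{step1}
\avg\sum_j\|\nabla_yu_{j,t}\|^2dt\ge\avg\!\!\int_{\R^2}2\pi\tr\sigma_t(y)^2\,dy\,dt .
\end{equation}

For almost every $(t,y)$, let $A(t,y)=-\Delta_z+V(t,y,\cdot)$ in $\G'$, and let $a_{t,y}$ be its form. Then
\[
\sum_ja_{t,y}[u_{j,t}(y,\cdot)]\ge-\tr A_-(t,y)\,\sigma_t(y).
\]
We complete the square in the Hilbert-Schmidt class and use (A) with $\gamma=2$ and $n=d-2$. For $d=2$ the last step is an identity.
\begin{align}\notag
2\pi\tr\sigma_t(y)^2+\sum_ja_{t,y}[u_{j,t}(y,\cdot)]&\ge-\frac1{8\pi}\tr A_-(t,y)^2\\
\label{step2}&\ge-\frac{\Lcl_{2,d-2}}{8\pi}\int_{\R^{d-2}}\tr V_-^{1+\frac d2}\,dz .
\end{align}
By \eqref{cl},
\[
\frac{\Lcl_{2,d-2}}{8\pi}=\frac1{(4\pi)^{d/2}\,\Gamma(2+\frac d2)}=\Lcl_{1,d}.
\]
Integrating \eqref{step2} in $(t,y)$ and adding \eqref{step1} yields \eqref{goal}.

For $\gamma>1$ we argue as in \cite{AL}. For $\tau>0$ the potential $V_\tau=-(V+\tau)_-$ satisfies \eqref{V} with $r=1+d/2$, and $Q_V+\tau\ge Q_{V_\tau}$. Therefore
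\begin{align*}
\tr(Q_V)_-^\gamma&=\gamma(\gamma-1)\int_0^\infty\tau^{\gamma-2}\tr(Q_V+\tau)_-\,d\tau\\
&\le\gamma(\gamma-1)\,\Lcl_{1,d}\,\avg\!\!\int_{\R^d}\int_0^\infty\tau^{\gamma-2}\tr(V+\tau)_-^{1+\frac d2}\,d\tau\,dx\,dt .
\end{align*}
The $\tau$-integral equals $B(\gamma-1,2+\frac d2)\tr V_-^{\gamma+d/2}$, where $B$ is the Beta function. With \eqref{cl} this gives \eqref{maineq}.

For the last two assertions take $\G=\mathbb C$ and $V=-(\mu-|x|^2)_+$. Since $V\le|x|^2-\mu$, formula \eqref{rot} gives $Q_V\le H_0-\mu$. Hence
\[
\tr(Q_V)_-^\gamma\ge\tr(H_0-\mu)_-^\gamma .
\]
The ratio of $\tr(H_0-\mu)_-^\gamma$ to $\Lcl_{\gamma,d}\int(\mu-|x|^2)_+^{\gamma+d/2}dx$ tends to $1$ as $\mu\to\infty$. For $\gamma<1$ it exceeds $1$ for suitable $\mu$, by the theorem of Helffer and Robert \cite{HR}.
\end{proof}

\noindent\textbf{Remark.} The proof uses only the factor $U_t^y$. Thus \eqref{goal} also holds if one averages over the oscillator in two of the variables and leaves the others alone.

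\subsection{Kinetic energy inequalities}
From now on $\G=\mathbb C$.

\begin{corollary}\label{kin}
Let $d\ge2$. Every state $D$ satisfies
\begin{equation}\label{kineq}
K_d\,\avg\!\!\int_{\R^d}\rho_t^{1+\frac2d}\,dx\,dt\le\frac12\tr H_0D ,
\end{equation}
and the constant is sharp. If $D$ commutes with $H_0$, then
\begin{equation}\label{static}
\tr(-\Delta)D\ge K_d\int_{\R^d}\rho_0^{1+\frac2d}\,dx .
\end{equation}
\end{corollary}

\begin{proof}
Let $J$ be the average on the left of \eqref{kineq}, without the factor $K_d$. It is finite by the Gagliardo-Nirenberg inequality. Theorem~\ref{main} with $\gamma=1$ and $V=-c\rho_t^{2/d}$ gives
\[
\tfrac12\tr H_0D-cJ\ge-\tr(Q_V)_-\ge-\Lcl_{1,d}\,c^{1+\frac d2}J .
\]
We have $(1+\frac d2)\Lcl_{1,d}=\Lcl_{0,d}$, so the choice $c=(\Lcl_{0,d})^{-2/d}$ yields \eqref{kineq}.

If \eqref{kineq} held with a larger constant, H\"older's inequality would give the scalar case of \eqref{maineq} for $\gamma=1$ with a smaller one. This is impossible. Finally, if $D$ commutes with $H_0$, then $U_tDU_t^*=D$, and \eqref{static} follows from \eqref{virial} and \eqref{kineq}.
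\end{proof}

By \eqref{virial}, the case $\nu_j=1$ of \eqref{kineq} is \eqref{avgkin}. In particular, every orthonormal system in $\Sigma$ satisfies \eqref{conj} at a set of times of positive measure. By translations and dilations, \eqref{static} extends to states which commute with any operator $-\Delta+\lambda^2|x-x_0|^2$, $\lambda>0$.

\smallskip
\noindent\textbf{Remark.} The restriction $d\ge2$ is necessary. For $d=1$ we have $K_1=\pi^2/3$, and for the projection onto $\phi_0$ the two sides of \eqref{kineq} are $\pi/(3\sqrt3)>1/2$ and $1/2$.

\section{Sharp estimates for the free evolution}

\subsection{Orthonormal systems in $\Sigma$}
For orthonormal $u_j\in L^2(\R^d)$ and $\nu_j\ge0$ put
\[
n(s,x)=\sum_j\nu_j|e^{is\Delta}u_j(x)|^2 .
\]

\begin{corollary}
Let $d\ge2$. For every state $D$,
\[
\int_\R\int_{\R^d}n^{1+\frac2d}\,dx\,ds\le\frac\pi{2K_d}\,\big(\tr(-\Delta)D\big)^{\frac12}\big(\tr|x|^2D\big)^{\frac12},
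\]
and the constant is sharp.
\end{corollary}

\begin{proof}
We use the lens transform. Let $2s=\tan t$ with $|t|<\pi/2$. Then
\[
e^{-is\Delta}xe^{is\Delta}=x+2sp=(\cos t)^{-1}U_t^*xU_t ,
\]
so $n(s,x)=(\cos t)^d\rho_t(x\cos t)$. Hence the left side equals
\[
\frac12\int_{-\pi/2}^{\pi/2}\int\rho_t^{1+\frac2d}\,dx\,dt .
\]
The inner integral is $\pi$-periodic in $t$, since $\rho_{t+\pi}(x)=\rho_t(-x)$. By \eqref{kineq} the left side is therefore at most $\frac\pi{4K_d}\tr H_0D$. It is invariant under unitary dilations of $D$, and we optimize over them. A smaller constant would improve \eqref{kineq}, by the inequality between the geometric and arithmetic means.
\end{proof}

\subsection{The Strichartz inequality for $d=2$}
It was proved in \cite{FLLS} that $\|n\|_{L^2(\R^3)}\le C\|\nu\|_{\ell^{4/3}}$ for $d=2$. For a single function the best constant is $1/2$, see \cite{Fos,HZ}. For general systems it is larger.

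\begin{theorem}\label{str}
Let $d=2$. For all orthonormal $u_j\in L^2(\R^2)$ and all $\nu_j\ge0$,
\begin{equation}\label{streq}
\|n\|_{L^2(\R^3)}\le2^{-3/4}\Big(\sum_j\nu_j^{4/3}\Big)^{3/4},
\end{equation}
and the constant is sharp.
\end{theorem}

\begin{proof}
For real $V\in C_0^\infty(\R^3)$ let $T=\int e^{-is\Delta}V(s,\cdot)e^{is\Delta}ds$. Then
\[
\iint Vn\,dx\,ds=\sum_j\nu_j\langle Tu_j,u_j\rangle .
\]
By H\"older's inequality for Schatten norms, \eqref{streq} follows from
\begin{equation}\label{dual}
\tr T^4\le\tfrac18\|V\|_{L^2(\R^3)}^4 .
\end{equation}

Write $V(s,x)=\int v(s,\xi)e^{i\xi\cdot x}d\xi$. Let $m$ and $m^\sharp$ be the images of the finite measures $v\,ds\,d\xi$ and $|v|\,ds\,d\xi$ under the map $(s,\xi)\mapsto(\xi,2s\xi)\in\R^4$. Then $T=\int W(\zeta)\,m(d\zeta)$. We have $W(\zeta)W(\zeta')=e^{i\beta(\zeta,\zeta')}W(\zeta+\zeta')$ with a real bilinear form $\beta$. So
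\[
T^2=\int W(\zeta)\,\kappa(d\zeta),
\]
where $\kappa$ is the image of $e^{i\beta}\,m\otimes m$ under addition. In particular $|\kappa|\le m^\sharp*m^\sharp$.

Put $F(s,x)=\int|v(s,\xi)|e^{i\xi\cdot x}d\xi$. Then $\|F\|_{L^2}=\|V\|_{L^2}$, and the Fourier transform of $m^\sharp$ is
\[
b_F(x,k)=\int F(s,x+2sk)\,ds .
\]
By \eqref{xray}, $\|b_F\|_{L^4}^4\le\frac{\pi^2}2\|V\|_{L^2}^4$. Hence $m^\sharp*m^\sharp$ has a density in $L^2$, and so does $\kappa$. By \eqref{weyl} and Plancherel's theorem,
\[
\tr T^4=(2\pi)^2\|\kappa\|_{L^2}^2\le(2\pi)^2\|m^\sharp*m^\sharp\|^2_{L^2}=(2\pi)^{-2}\|b_F\|_{L^4}^4\le\tfrac18\|V\|_{L^2}^4 .
\]
This is \eqref{dual}.

To prove sharpness take $V\ge0$, $V\ne0$, and let $V_\varepsilon(s,x)=\varepsilon V(\varepsilon s,\varepsilon x)$. The corresponding operator is $T_\varepsilon=\int W(\varepsilon\xi,\eta)\,m(d\xi\,d\eta)$. Therefore
\[
\frac{\tr T_\varepsilon^4}{\|V_\varepsilon\|^4_{L^2}}=\frac{(2\pi)^2\|\kappa_\varepsilon\|_{L^2}^2}{\|V\|_{L^2}^4},
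\]
where $\kappa_\varepsilon$ is defined like $\kappa$, with $\varepsilon\beta$ in place of $\beta$. As $\varepsilon\to0$, $\kappa_\varepsilon\to m*m$ in total variation. The densities are dominated by that of $m^\sharp*m^\sharp$, so they also converge in $L^2$. Thus the quotient tends to $(2\pi)^{-2}\|b_V\|_{L^4}^4/\|V\|_{L^2}^4$.

By (C) this limit approaches $1/8$ when $V$ approaches $(1+s^2+|x|^2)^{-1}$ in $L^2$. Finally let the $u_j$ be the eigenfunctions of $T_\varepsilon\ge0$ and the $\nu_j$ the cubes of its eigenvalues. Then $\iint V_\varepsilon n\,dx\,ds=\|T_\varepsilon\|_{\mathfrak S_4}\|\nu\|_{\ell^{4/3}}$, so the constant in \eqref{streq} cannot be lowered.
\end{proof}

\end{document}
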